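# Approximating rotation distance within a factor 3/2 + ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computing the flip distance between two triangulations of a convex polygon, or equivalently the rotation distance between two binary trees, was recently shown to be NP-hard. The best approximation ratio known has been 2. For every ε > 0 we give a deterministic polynomial-time algorithm with ratio 3/2 + ε. The proof combines the strong convexity of the faces of the associahedron with a new decomposition theorem for pairs of non-crossing matchings.

## 1. Introduction

Let T and T′ be triangulations of a convex polygon. Let d be the least number of flips that transform T into T′, and let n be the number of diagonals of T that are not in T′. Then n ≤ d ≤ 2n.

**Previous results.** Culik and Wood [3] asked in 1982 for the complexity of computing d. Dorfer [4] proved in 2026 that the problem is NP-hard. A path of length at most 2n can be found in linear time, which gives a 2-approximation (Cleary and St. John [2], building on [3, 10]). Li and Zhang [6] obtained the ratio 1.97 for triangulations without internal triangles, and the ratio 2 − 2/(4(Δ−1)(Δ+6)+1) when every vertex meets at most Δ diagonals. Whether any constant below 2 can be achieved in general is stated as an open problem in [4]. We solve it.

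**Theorem 1.** For every ε > 0 there is a deterministic polynomial-time algorithm that finds a flip path from T to T′ of length at most

min{ 2n, d + 2(d − n) + εn }.

In particular, flip distance in convex polygons and rotation distance can be approximated within a factor 3/2 + ε.

The ratio follows by averaging the two bounds and using n ≤ d. The first assertion says more: it approximates the excess d − n within a factor 3, up to the additive term εn. The degree of the polynomial grows very quickly as ε decreases, so the algorithm is not practical. Whether there is an approximation scheme remains open.

The main structural ingredient is the following theorem.

**Theorem 2.** For every δ > 0 there is w₀ with the following property. Let the points 1, …, 2N be matched by N chords, each red or blue, with no two chords of the same colour crossing. Then there is a binary tree of subsets of {1, …, 2N} such that:

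- the root is the whole set, and the two children of a set partition it;
- every set is a union of at most w₀ intervals, and every leaf has at most w₀ points;
- at most δN chords have their ends in different leaves.

Planar separators give small leaves and few separated chords. The new point is that the number of intervals is bounded at every level of the tree.

**Method.** Lower bounds on d usually count tetrahedra in a triangulated ball [9, 10]. Such bounds can be off by a factor arbitrarily close to 3/2 [11]. We compare our path directly with an unknown geodesic. We project the geodesic to every set of the tree in Theorem 2. Strong convexity [10] lets us simplify each projection until it interacts with the rest of the polygon only boundedly many times. A dynamic program can then enumerate the interactions. This uses the convexity of the polygon in an essential way: Pournin and Wang [9] show that one puncture or one reflex vertex can destroy strong convexity.

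Section 2 recalls tools from [8, 10]. Projections onto the parts of a triangulated sphere were used for fillings in [5]. The proof of Theorem 2 borrows the shifting idea of Baker [1] and the random mating of Miller and Reif [7].

Section 3 describes the algorithm, Section 4 analyses it, and Section 5 proves Theorem 2.

## 2. Preliminaries

A *triangulation* of a cyclically ordered set V is a maximal set of pairwise non-crossing edges on V, sides included. It has at most 2|V| edges. For two triangulations put

κ(U,U′) = max{0, 2|U∖U′| − 1}.

A flip path from U to U′ of length at most κ(U,U′) can be found in polynomial time. Cut along the common diagonals, and in each part pass through the fan at an end of a diagonal of U.

A *contraction* is a surjection f of cyclically ordered sets that collapses some arcs to points. We apply it to triangulations edge by edge, discarding loops.

**Lemma 3.** The image of a triangulation under a contraction f is a triangulation. If U → U′ is a flip in a quadrilateral on which f is injective, then f(U) → f(U′) is the flip in the image quadrilateral. For any other flip, f(U) = f(U′).

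*Proof.* It suffices to collapse one side. This collapses the triangle on that side and preserves all other triangles. If the side belongs to the quadrilateral, both triangulations of the quadrilateral become the same triangle. ∎

A *history* is a sequence U₀, …, U_d of triangulations in which each step is a flip or does nothing. The *life* of an edge is the set of times at which it is present.

**Lemma 4 (combing [10]).** Suppose an edge sv is present at times t₁ < t₂ and absent at some time between them. For all t₁ ≤ t ≤ t₂, replace each edge uu′ of U_t that crosses sv by su and su′, and add sv. Then:

1. The result is a history with the same ends and fewer flips.
2. Each of its flips comes from the original flip at that step, with at most one vertex replaced by s.
3. All new edges meet s. An edge that avoids s and whose life was an interval either keeps its life or disappears altogether.

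*Proof.* On each side of sv, the new triangulation is the image of U_t under the contraction sending the vertices strictly on the other side to s. A flip survives on one side only if three of its vertices lie strictly on that side or equal v. It therefore survives on at most one side, and a flip that removes sv survives on neither. The triangulations at times t₁ and t₂ are unchanged. This proves 1 and 2. For 3, the life of an edge crossing sv avoids t₁ and t₂. If it is an interval, it lies inside or outside [t₁,t₂]. ∎

Thus every life in a geodesic is an interval; this is strong convexity. In particular, d is additive when the polygon is cut along common diagonals. **From now on T and T′ have no common diagonal**, so each has n diagonals. We also assume that n exceeds a constant depending on ε, since smaller instances can be solved exactly.

## 3. The algorithm

Fix constants w ≤ r, to be chosen in Section 4.

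**Pieces.** A *piece* Q is a non-empty set V(Q) of vertices of the polygon, partitioned into *inner* vertices I(Q) and at most w *border* vertices. We require that both neighbours on the polygon of every inner vertex lie in V(Q). A *run* is a maximal arc of inner vertices. A *gap* is a maximal arc of vertices outside V(Q). There are at most w runs and w gaps.

There are n^{O(w)} pieces. The *root piece* has every vertex inner. We say that Q *splits* into Q₁ and Q₂ if

V(Q) = V(Q₁) ∪ V(Q₂), I(Q₁) ∪ I(Q₂) ⊆ I(Q), I(Q₁) ∩ V(Q₂) = I(Q₂) ∩ V(Q₁) = ∅.

**Layouts and programs.** A *layout* of Q is a family of subsets of V(Q), called *rooms*, such that:

- the convex hulls of the rooms have disjoint interiors;
- every room contains an inner vertex;
- every inner vertex lies in exactly one room, together with its two neighbours.

A triangulation of V(Q) *fits* the layout if it contains the sides of every room. A *program* is a sequence of at most 4w² layouts. Each room is a union of runs and border vertices, so the number of programs of Q is bounded in terms of w.

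**Walks.** A *walk* for the program (L₁, …, L_p) is a sequence of triangulations of V(Q), divided into p consecutive non-empty phases, such that those in phase i fit L_i. Consecutive triangulations may differ arbitrarily. The *cost* of the walk U₀, …, U_ℓ is

2|U₀∖T| + Σ_j κ(U_{j−1},U_j) + 2|U_ℓ∖T′|.

A walk on the root piece yields a flip path from T to T′ whose length is at most its cost.

Let Q split into Q₁ and Q₂. A triple (L,L′,L″) of layouts of Q, Q₁, Q₂ is *admissible* if the rooms of L′ and L″ have hulls with pairwise disjoint interiors and each of them lies in a room of L. Programs Π, Π₁, Π₂ are *compatible* if they can be traversed together from start to end through admissible triples, each program advancing by zero or one position at each move.

**Lemma 5 (gluing).** There is c₀ = c₀(w) ≥ 1 such that, for compatible Π, Π₁, Π₂, walks for Π₁ and Π₂ of costs F₁ and F₂ can be combined in polynomial time into a walk for Π of cost at most F₁ + F₂ + c₀.

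*Proof.* For each admissible triple, fix a triangulation of V(Q) containing the sides of the rooms of all three layouts. Given U′ fitting L′ and U″ fitting L″, retriangulate the rooms of L′ as in U′ and those of L″ as in U″. The result fits L. Its edges at vertices of I(Q₁) are exactly those of U′, and its edges at vertices of I(Q₂) are exactly those of U″. Its other edges join border vertices of Q₁ or Q₂, so there are at most 4w of them.

Now follow the traversal, which has at most 12w² distinct triples. On entering a triple, make one step that moves each walk whose program has advanced to the start of its new phase. Then run through these new phases, one after the other.

A step inside a phase costs no more than it did before. An entering step costs at most 8w + 2 more than the steps it replaces. Each end term exceeds the sum of the corresponding end terms by at most 8w. ∎

**The dynamic program.** Keep a number F(Q,Π) for every piece and program. If |V(Q)| ≤ 2r, initialise it to the least cost of a walk for Π. This is a shortest-path problem of bounded size. Initialise all other entries to ∞. Then repeat the following 4n times, for all splits and all compatible programs:

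F(Q,Π) ← min{ F(Q,Π), F(Q₁,Π₁) + F(Q₂,Π₂) + c₀ }.

If an entry of the root piece is at most 2n, unfold the smallest one. This takes at most 2n gluings and gives a flip path no longer than the entry. Otherwise output a path of length at most κ(T,T′) ≤ 2n. For fixed w and r the running time is polynomial.

It remains to choose w and r so that some root entry is at most 3d − 2n + εn.

## 4. Analysis

### 4.1 A tree of pieces

An edge of T or T′ is *broken at* a piece P if it joins I(P) to a vertex outside V(P). Let b_P be the number of these edges.

**Lemma 6.** For every δ > 0 there is w such that, whenever w ≤ r < n, there is a binary tree of pieces with these properties. Its root is the root piece, and every internal piece splits into its children. Every leaf has at most 2r vertices. The tree has depth at most 4n and O(n/r) nodes, with an absolute implied constant. Finally, the sum b of the b_P over all leaves P is at most δn.

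*Proof.* List the 4n ends of the diagonals of T and T′ vertex by vertex around the polygon. At each vertex, order them so that diagonals of the same triangulation do not cross. Every vertex receives a point, because T and T′ have no common diagonal. Apply Theorem 2 with δ/4, and set w = 12w₀.

We first coarsen the tree. The sets with more than r points form a subtree with O(n/r) leaves, each having at most 2r points. This subtree consists of O(n/r) unbranched chains, and consecutive sets of a chain differ by at most r points. In each chain keep the first set, the last set, and enough others that consecutive kept sets differ by between r and 2r points. The last difference may be smaller. Make these differences leaves. The new tree has O(n/r) nodes, and each of its sets is a union of at most 2w₀ intervals.

For a set X of this tree, let V consist of the vertices that have a point in X. Call a vertex inner if all its points, and all the points of its two neighbours, lie in X. Each end of an interval of X accounts for at most three border vertices. So this defines a piece, and the splitting conditions hold. A broken edge has its ends in different leaves and is broken at no more than two leaves. Hence b ≤ 2(δ/4)(2n) = δn. ∎

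Fix this tree and a geodesic γ = (T₀, …, T_d) from T to T′. The algorithm needs to know neither of them.

### 4.2 Projecting the geodesic

For a piece Q of the tree, let Q\* be obtained from the polygon by collapsing each gap to a new vertex, called a *star*. An edge of Q\* is *real* if neither end is a star.

We define a history γ_Q on Q\*, from the root down. At the root it is γ. For any other piece, first contract the history of its parent onto Q\*. Then, as long as some edge sv with s a star has a life that is not an interval, apply Lemma 4 to it. This terminates because the number of flips decreases. Lemmas 3 and 4 give the following properties.

- **(A)** Every life in γ_Q is an interval. The ends of γ_Q are the contractions of T and T′.
- **(B)** A real edge that occurs in γ_Q has the same life as in the history of the parent, and hence the same life as in γ.
- **(C)** Every flip of γ_Q comes from the flip of the parent at the same step, with some vertices replaced by stars. No two vertices of that flip of the parent lie in the same gap of Q.

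Call an edge of Q\* *special* if neither end is inner. Call a flip *critical* if it creates or removes a special edge. At most 2w vertices of Q\* are not inner. By (A), there are fewer than 4w² critical flips. They divide γ_Q into *epochs*, during each of which the set of special edges is constant.

Cut Q\* along the special edges of an epoch. Keep the faces that contain an inner vertex, and delete their stars. The resulting vertex sets are the rooms of a layout. The layouts of the successive epochs form a program Π_Q.

**Lemma 7.** If Q has children Q₁ and Q₂, then Π_Q, Π_{Q₁}, Π_{Q₂} are compatible.

*Proof.* We show that the three layouts at any time t are admissible.

In a face that contains an inner vertex, every triangle and every diagonal has an inner vertex. So the inner vertices of the face induce a connected graph, and each other vertex of the face is adjacent to one of them. A room therefore consists of a component C of the graph induced on the inner vertices, together with the non-star neighbours of C. By (B), every room of a child lies in a room of the parent.

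Let A and A′ be rooms of different children, with components C and C′. Then C ∩ A′ = C′ ∩ A = ∅, and the edges defining both rooms belong to T_t. Take y ∈ C′. It lies strictly between two cyclically consecutive vertices u and v of A. There is a path in T_t from u to v with all its interior vertices in C.

An edge from y to a vertex of A′ outside the closed arc [u,v] would cross this path. So the neighbours of y in A′ lie in that arc, and those in C′ lie in its interior. Since C′ is connected, A′ ⊆ [u,v]. Thus the hulls of A and A′ have disjoint interiors. ∎

### 4.3 Removing the stars

Let P be a leaf. A *spoke* is an edge of γ_P that joins a star to an inner vertex. Its *class* is the pair formed by the star and the run containing that vertex. There are at most w² classes.

A spoke is a *founder* if it is created by a flip whose other two vertices lie outside its run. At that moment it is the only spoke of its class. Hence at most one founder of each class is present at any time.

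Let ℓ_P be the number of non-critical flips of γ_P. Let y_P be the number of these flips that create a spoke which is not a founder.

**Lemma 8.** There is a walk for Π_P of cost at most ℓ_P + 2y_P + 4b_P + c₁, where c₁ depends only on w.

*Proof.* Here O(1) denotes a quantity bounded in terms of w.

*Step 1: reorder.* Consider all flip paths that have the same start and the same flips as γ_P, with the critical flips in the same order. Choose one that minimises the sum of the positions of the critical flips. Lives are still intervals, and the founders and the program are unchanged.

Number the critical flips. The *span* of a spoke is the set of critical flips just before and just after which it is present. It is an interval. We claim:

> If two spokes sx and sx′ of one class have spans containing [i,j], then from critical flip i to critical flip j no flip takes place in the polygon bounded by sx, sx′ and the part of the run between x and x′.

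Otherwise take the last such flip. It is not critical, since that polygon has only one vertex that is not inner. It commutes with all subsequent flips up to and including critical flip j. Postponing it until after that flip contradicts minimality.

*Step 2: park the spokes.* Fix a class, and let S(i,j) be the set of its spokes whose span contains [i,j]. By the claim, these spokes are consecutive around the star during that period. The spokes whose span is exactly [i,j] form the set

S(i,j) ∖ (S(i−1,j) ∪ S(i,j+1)).

They therefore fall into at most three batches of consecutive spokes. In total there are O(1) batches.

Let sx₁, …, sx_p be a batch with span [i,j]. Just before critical flip i, flip sx₂, …, sx_{p−1} in this order. They become x₁x₃, …, x₁x_p. Undo these flips just after critical flip j. This is legal, because nothing else happens in the polygon sx₁⋯x_p in the meantime, and different batches use different triangles.

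The added flips are not critical. Now only O(1) spokes are present just before or just after any critical flip.

We have added at most two flips for each spoke with non-empty span. Among these spokes, O(1) are founders, O(1) are created by critical flips, and at most b_P are present at the start. At most y_P remain. So the new path has length at most ℓ_P + 2y_P + 2b_P + O(1).

*Step 3: contract.* In each epoch, take each face that defines a room, and contract each of its stars to the next non-star vertex of that face in clockwise order. That vertex is a border vertex. This triangulates the rooms. Complete them to a triangulation of V(P), using the same additional edges throughout the epoch. Write Φ(U) for the triangulation obtained from U.

The triangulations Φ(U) form a walk for Π_P. By Lemma 3, each step within an epoch costs at most 1.

The edges of Φ(U) at inner vertices are the real edges of U at inner vertices and the images of the spokes. There are at most 2w other edges. By Step 2, the step at a critical flip therefore costs O(1). By (A), the two end terms total at most 2b_P + O(1). Adding up proves the lemma. ∎

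### 4.4 Counting

**Lemma 9.** Summing over the leaves, Σ_P (ℓ_P + 2y_P) ≤ d + 2(d − n + b).

*Proof.* Call a step of γ *good* if it creates an edge of T′ that is not broken at any leaf. At least n − b steps are good. We show that every step contributes at most 3 to the sum, and that a good step contributes at most 1.

If a step is a non-critical flip of γ_P, then both diagonals have an inner end. By (C), two adjacent vertices of the corresponding quadrilateral of γ lie in I(P). The sets I(P) are disjoint, so this happens for at most two leaves.

*Suppose it happens for exactly one leaf P.* The contribution is at most 3. It exceeds 1 only if the step creates a spoke xs in γ_P, where x ∈ I(P) and γ creates an edge xz. If the step were good, then z ∈ V(P), so xz would be present at the end of γ_P. By (B), this step would create xz in γ_P, a contradiction.

*Suppose it happens for two leaves P and P′.* The quadrilateral is x x′ z z′ in cyclic order, with x, x′ ∈ I(P) and z, z′ ∈ I(P′). Both diagonals join I(P) to I(P′), so the step is not good. It suffices to show that the spokes created in γ_P and γ_{P′} are founders, since the contribution is then 2.

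Let Q be the lowest common ancestor of P and P′, and let Q′ be its child on the side of P′. In γ_P the vertices z and z′ have become stars. The flip is non-critical, so x and x′ have not been replaced there, and hence not in γ_Q either. If x and x′ were in one run of P, they would lie in one gap of Q′. By (C), the step would then do nothing in γ_{Q′}, and so nothing in γ_{P′}.

Thus x and x′ lie in different runs of P, and the spoke created in γ_P is a founder. The same argument applies to P′. ∎

**Proof of Theorem 1.** Take δ = ε/12 and let w be given by Lemma 6. Apply Lemma 8 at the leaves and Lemma 7 at the internal nodes. By Lemma 9, the dynamic program finds a root entry of value at most

d + 2(d − n + b) + 4b + (c₀ + c₁)·O(n/r) ≤ 3d − 2n + εn/2 + (c₀ + c₁)·O(n/r).

The constants c₀ and c₁ depend only on w. Choose r so large that the last term is at most εn/2. ∎

## 5. Proof of Theorem 2

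We run a random process that cuts the real line into finer and finer intervals and treats the chords from the outside in. Chords already treated are kept aligned, so that later cuts do not separate them.

Choose integers k ≥ max{2, 10/δ}, R and m such that (8/9)^R ≤ 1/k and (1 − 1/k)^m ≤ 1/k. Put K₀ = (k+1)^m and K = kK₀. A large integer q will be chosen later. Put M = 2^q.

### 5.1 Stages and threads

The chords of each colour form a forest under nesting. The *height* of a chord is 1 if it has no children, and otherwise one more than the greatest height of a child. Any point lies between the ends of at most 2H chords of height at most H.

Let a(H) be the number of chords of height exactly H. It is non-increasing in H. So when H is a power of two, Ha(H) is at most twice the number of chords with height in (H/2, H]. Hence Σ_j 2^j a(2^j) ≤ 2N. Restricting j to a suitable residue class modulo q gives thresholds H₀ > H₁ > ⋯ > H_f with

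H₀ > N, H_{i−1} = M·H_i, H_f < M, Σ_i a_i H_i ≤ 2N/q, where a_i = a(H_i). (1)

In *stage i*, a chord is *active* if its height is at least H_i. The *threads* of stage i are the following coloured pairs of real points.

- For each active chord (x,y) with x < y, join x + t to y − t for all |t| ≤ 1/4. In particular, the chord itself is a thread.
- If (x,y) has exactly one active child (x′,y′), also join [x + 1/4, x′ − 1/4] to [y′ + 1/4, y − 1/4] by the decreasing affine bijection.

The active chords form a forest with a_i leaves, and hence with at most 2a_i maximal unbranched chains. The threads of one chain form a *band*, which is a decreasing homeomorphism between two disjoint intervals. There are at most 8a_i *band endpoints*.

Bands of the same colour use disjoint intervals. So each point lies on at most one thread of each colour, and the threads of stage i form a graph Γ_i of maximum degree 2. This graph does not depend on any random choice. From one stage to the next, some threads appear. Others vanish, namely when a chord acquires a second active child. Chords themselves never vanish.

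### 5.2 The state of the process

The state includes a finite set of *cuts* in ℝ. The complementary open intervals are the *cells*. Threads with an end at a cut are ignored. All endpoints of the bands in use will be cuts.

A *strip* is the non-empty set of all threads of one colour between two given cells. It is a decreasing homeomorphism between subintervals of these cells. A band that meets j cells contains fewer than j strips, so there are at most twice as many strips as cells.

Every strip is *waiting*, *tied* or *dead*. When a strip is subdivided, its parts inherit its status. To *kill* a strip is to make it dead. A *unit* is a component of the graph formed by the cells and the tied strips. Each cell will meet at most one tied strip of each colour, and each unit will be of one of two kinds.

**Towers.** A *tower* is a path of at most K cells in which every tied strip is a bijection between its two cells. A single cell is a tower. A tower has two *ports*: the pairs (cell, colour) that have no tied strip. Waiting strips can meet a tower only at its ports.

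**Rings.** A *ring* is a tower of at most K₀ cells together with one more tied strip, the *closing strip*, which joins its two ports. No waiting strip will meet a ring.

Use the tower to identify all the cells of a ring with one interval J = (u,v). The cycle has even length, so going once around it is an increasing map. When a ring is created, use the band containing the closing strip to define this map on all of J, and extend it to an increasing homeomorphism h of ℝ. The closing threads are then exactly the pairs t → h(t) with t, h(t) ∈ J.

At the same moment, partition ℝ into *blocks*. Each fixed point of h is a block. In each component of {t : h(t) ≠ t}, choose an orbit (t_j)_{j∈ℤ}, and divide the component into half-open blocks at the points t_j with j in a uniformly random residue class modulo k. A given closing thread joins different blocks with probability at most 1/k. Each orbit has at most k points in a block.

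We use two operations.

**Cut at a point.** In a tower, cut at the point and at its images in all the other cells. This leaves two towers.

In a ring, suppose first that the point t ∈ J is a fixed point or an end of a block. Cut all the cells at t, and kill the closing threads that go from one side of t to the other. All of them join different blocks. Each side is a tower, or a ring with the same h and the same blocks.

For any other t, first cut in this way at those ends of its block that lie in J. Then *unroll* the part (u′,v′) containing t: cut all its cells at the points of (u′,v′) that lie in the h-orbits of u′, v′ and t. Now h maps each new interval either onto another one or outside (u′,v′), and it creates no cycle. So this part becomes a collection of towers with at most kK₀ = K cells each.

In every case the operation makes O(K) cuts, all within one unit.

**Join.** Suppose we are given strips, each running between ports of two different towers, such that every tower meets them in at most one port. Cut each tower at the ends of these strips, and tie them. Each of them becomes a bijection between two cells. Each resulting unit is a tower made from at most two of the cut towers.

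### 5.3 The process

Start with no cuts and no threads. For i = 1, …, f, perform stage i as follows.

**Step 1.** Still using the threads of stage i−1, cut at every M-th band endpoint of stage i, one point at a time. Each cell now contains fewer than M of these endpoints.

**Step 2.** Cut at all the remaining band endpoints of stage i. Then pass to the threads of stage i. Each old strip survives or vanishes as a whole, and no strip mixes old and new threads. A new strip is waiting if its two sides lay in the same cell at the end of Step 1. Otherwise it is dead.

A tower that loses strips falls into towers. A ring that loses strips also falls into towers, except that the closing strip may still connect two of them. In that case apply Join to it. A ring that loses no strip meets no new thread, because each of its cells is covered by surviving old threads of both colours.

**Step 3.** Perform R *rounds* as follows, and then kill all strips that are still waiting.

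(a) Kill every waiting strip that meets a tower with more than K₀ cells.

(b) Each tower independently and uniformly picks one of three options: its first port, its second port, or "close". A waiting strip between the two ports of one tower is *selected* if that tower picks "close". Any other waiting strip is selected if both its ports are picked.

(c) Toss one coin for the whole round. With probability 1/k, kill all the selected strips. Otherwise apply Join to the selected strips between different towers, and tie the other selected strips to form rings. In each new ring, unroll the blocks that meet J ∖ (h(J) ∩ h⁻¹(J)).

The last set is covered by the interval between h⁻¹(u) and h(u) and the interval between h⁻¹(v) and h(v). So at most six blocks are unrolled in each new ring. Afterwards no waiting strip meets a ring. By (a), Join creates towers with at most 2K₀ ≤ K cells. Thus all the requirements of §5.2 are maintained.

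**Final step.** After stage f, cut at the half-integer following every M′-th point of {1, …, 2N}, one at a time. The constant M′ will be chosen below.

Let z_i be the number of cuts after stage i. Steps 1 and 2 make O(a_i) cut operations, plus O(1) for each ring. Each round makes O(1) cut operations for each cell. Hence there is a constant C, depending on K and R but **not on q**, such that

z_i ≤ C(z_{i−1} + a_i). (2)

We may also assume that Step 1 makes at most Ca_i/M cuts, and that a single cut operation makes at most C.

### 5.4 The tree

Record the partition into units at the start, after each operation of Step 1 and of the final step, and at the end of each stage. For this purpose, assign each cut point to the cell on its left.

Waiting strips are created only inside cells that exist at the end of Step 1. So each recorded partition refines the previous one.

Between two records, each unit is divided into boundedly many cells. For a single cut operation this is clear. At the start of Step 2, a unit has at most K cells and contains fewer than KM band endpoints. The count that gave (2) applies inside this unit and gives the bound.

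We thus have a tree of bounded degree whose sets are unions of at most K intervals. Restrict the sets to {1, …, 2N}, discard empty and repeated sets, and make the tree binary by grouping children. Every set is a union of boundedly many intervals, and every leaf has at most KM′ points. These bounds depend only on K, R, M and M′.

It remains to bound the expected number of chords whose ends lie in different leaves.

### 5.5 Chords hit by cuts

Say that a chord is *hit* if a cut falls on one of its ends, or if a cut falls between its ends before Step 2 of the stage in which it becomes active. For a chord that never becomes active, every cut between its ends counts.

A cut made in Step 1 of stage i hits at most 3H_{i−1} chords. A later cut of that stage hits at most 3H_i. Take q large enough that M ≥ 2C. By (2),

z_i H_i ≤ z_{i−1} H_{i−1}/2 + C a_i H_i.

With (1), this gives Σ z_i H_i ≤ 4CN/q. So the number of chords hit during the stages is at most

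Σ_i ( 3C a_i H_i + 3 z_i H_i ) ≤ 18CN/q.

The final step hits at most (2N/M′)·C·3M chords. Choose q, and then M′, so large that at most δN/2 chords are hit in total.

### 5.6 Chords that are killed

The remaining difficulty is rule (a), which kills strips next to tall towers. The coin in (c) makes tall towers unlikely.

**Lemma 10.** Suppose a path of tied threads lies in a tower at some moment, and its threads were first tied in at most j different rounds. Then it has fewer than (k+1)^j threads.

*Proof.* We use induction on j; the case j = 0 is trivial. Consider the last of these rounds. We claim that at most k threads of the path were tied in it.

If they were tied by Join, the whole path lies in a tower formed from two towers. It then contains only one such thread.

Otherwise they are closing threads of a ring containing the path. Consider the first moment at which the unit containing the path stops being a ring. Either a block containing the path is unrolled, or a strip of the ring vanishes. The path has at most k closing threads in the first case, and at most one in the second. This proves the claim.

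Deleting these threads leaves at most k+1 subpaths. Each of them lay in a tower at the start of that round and was tied in at most j−1 rounds. So the path has at most k + (k+1)((k+1)^{j−1} − 1) = (k+1)^j − 1 threads. ∎

Fix a path of K₀ = (k+1)^m threads in Γ_i. By Lemma 10, if it ever lies in a tower, then its threads were selected in more than m different rounds, and the coin spared them every time. This has probability at most (1 − 1/k)^m ≤ 1/k.

Now consider a chord that is not hit. If it never becomes active, its ends remain in one cell. If it becomes active in stage i, it starts as a waiting thread, and its ends finish in the same unit unless that thread is killed. There are four ways in which this can happen.

1. *It is still waiting after R rounds.* In each round, a waiting strip that survives (a) is selected with probability at least 1/9. So this has probability at most (8/9)^R ≤ 1/k.
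2. *It is selected and killed by the coin.* This has probability at most 1/k.
3. *It is tied as a closing thread and joins different blocks.* This has probability at most 1/k. No other tied thread is ever killed.
4. *It is killed by rule (a).* Then the K₀ threads that follow it in Γ_i, from one of its two ends, lie in a tower. These two paths are fixed in advance. So this has probability at most 2/k.

The total probability is at most 5/k ≤ δ/2. Together with §5.5, the expected number of chords with ends in different leaves is at most δN. Some outcome of the process achieves this bound, which proves Theorem 2. ∎
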